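# The cubic heat and Allen–Cahn equations with white noise initial data at strong coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\Delta u-u^3$ with short-range random data at and beyond the scaling critical regularity, with no smallness assumption. In the critical dimension $d=2$ we prove the universal law $\mathbb Eu(t,x)^2\sim(6t\log t)^{-1}$ and a Gaussian scaling limit. In every dimension $d\ge2$ we find the size and the limiting law of the solution started from mollified white noise. We deduce that the Allen–Cahn equation started from mollified white noise forms fronts on the nodal set of the Bargmann–Fock field, and that these fronts move by mean curvature.

## 1. Introduction

We consider on $\mathbb R^d$ the equations
$$\partial_tu=\Delta u-u^3,\tag{1}$$
$$\partial_t\varphi=\Delta\varphi+\varphi-\varphi^3.\tag{2}$$
Equation (1) is well posed in the Hölder–Besov space $\mathcal C^s$ for $s>-2/3$. Chevyrev, Oh and Wang [COW] proved norm inflation for $s\le-2/3$. The scaling critical exponent is $-1$. White noise $\xi$ has regularity just below $-d/2$, so it is critical for $d=2$ and supercritical for $d\ge3$.

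Take a mollifier $\rho$ and the datum
$$\lambda\,\varepsilon^{-1}(\rho*\xi)(x/\varepsilon).\tag{3}$$
Here $\lambda$ is the dimensionless coupling. White noise mollified at scale $\varepsilon$ corresponds to $\lambda=\varepsilon^{1-d/2}$, which is $1$ for $d=2$ and diverges for $d\ge3$.

### Previous results

* **Subcritical data.** For $\lambda=\varepsilon^{1-\alpha}$ with $0<\alpha<1$, Hairer, Lê and Rosati [HLR] proved that (2) forms fronts on the nodal set of the Bargmann–Fock field, which then move by mean curvature. They single out white noise as the natural datum but describe that case as not feasible. A general local theory for subcritical random data is in [CM].
* **Weak coupling in $d=2$.** For $\lambda=\hat\lambda/\sqrt{\log(1/\varepsilon)}$, the normalised solution converges in $L^2$ to a multiple of the linear solution. Gabriel, Rosati and Zygouras [GRZ] proved this for small $\hat\lambda$, and Castillo and Dunlap [CD] for every fixed $\hat\lambda$.
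* **Fixed coupling in $d\ge3$.** Piernot and Ying [PY] proved a central limit theorem for (1) at fixed $\lambda$.

None of these results covers mollified white noise itself in any dimension $d\ge2$. We treat every coupling that is bounded below.

### New results

Write $P_t=e^{t\Delta}$, with kernel $p_t$, and $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. The symbol $\Rightarrow$ denotes convergence in law for the locally uniform topology, on $(0,\infty)\times\mathbb R^d$ unless stated otherwise.

A continuous random field $u_0$ of polynomial growth is **admissible** with constant $\Lambda$ if:

* it is stationary and has the same law as $-u_0$;
* it is a measurable function of independent variables $(\omega_z)_{z\in\mathbb Z^d}$;
* the field $u_0^z$ obtained by resampling $\omega_z$ satisfies either $u_0^z=u_0$ outside $B(z,\Lambda)$, or $\|u_0(x)-u_0^z(x)\|_2\le\Lambda e^{-|x-z|/\Lambda}$ for all $x$.

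It is **associated** if bounded nondecreasing functions of finitely many of its values are nonnegatively correlated. For example, $\rho*\xi$ is associated when $\rho\ge0$ [Pi], and so is every nondecreasing function of it.

**Theorem 1 (universality in the critical dimension).** *Let $d=2$ and let $u$ solve (1) with an admissible datum. Exactly one of the following holds.*

**(A)** *For every $\delta>0$, as $t\to\infty$ and $\tau\to\infty$ respectively,*
$$\mathbb Eu(t,0)^2=\frac{1+O((\log t)^{\delta-1})}{6\,t\log t},\qquad \sqrt{\tau\log\tau}\;u(\tau t,\sqrt\tau x)\Rightarrow\sqrt{\tfrac{4\pi}3}\,P_t\xi(x).$$

**(B)** $\mathbb Eu(t,0)^2=O(t^{-1-1/150})$.

*Alternative (A) holds if $u_0$ is associated and not almost surely zero. It also holds if $u_0=\rho*\xi$, where $\rho$ is any nonzero $C^1$ function such that $\rho$ and $\nabla\rho$ decay exponentially.*

The constants do not depend on the amplitude or the law of the datum. The last case allows $\int\rho=0$. The linear solution then has variance $O(t^{-2})$, so the absorbing nonlinearity makes the solution much larger. This is a random counterpart of the high-to-low frequency transfer in [COW]. I do not know whether any nonzero admissible datum satisfies (B).

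In the next three theorems, $d\ge2$ and $\rho\in C_c^\infty$ is nonnegative with $\int\rho=1$.

**Theorem 2 (white noise data).** *Let $u_\varepsilon$ solve (1) with datum (3), where $\lambda=\lambda_\varepsilon$ is arbitrary subject to $\inf\lambda_\varepsilon>0$. Then $u_\varepsilon/\sigma_\varepsilon\Rightarrow P_t\xi$ for deterministic constants satisfying*
$$\sigma_\varepsilon^2=\frac{2\pi}{3\log(1/\varepsilon)}\quad(d=2),\qquad\sigma_\varepsilon\asymp\varepsilon^{d/2-1}\quad(d\ge3).$$

Let $\Psi$ be the Bargmann–Fock field, the centred Gaussian field with covariance $e^{-|x-y|^2/8}$. Let $\ell$ be the viscosity solution of level set mean curvature flow,
$$\partial_s\ell=|\nabla\ell|\operatorname{div}(\nabla\ell/|\nabla\ell|),\qquad \ell(0)=\ell_0:=\operatorname{sgn}(\Psi)\min\{1,\operatorname{dist}(\cdot,\{\Psi=0\})\}.$$
Put $\Phi(y)=y/\sqrt{1+y^2}$.

**Theorem 3 (fronts from white noise).** *Let $\varphi_\varepsilon$ solve (2) with datum (3), where $\inf\lambda_\varepsilon>0$. There are deterministic times*
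$$T_\varepsilon=\tfrac12\log\big(6\log\tfrac1\varepsilon\,\log\log\tfrac1\varepsilon\big)\quad(d=2),$$
$$T_\varepsilon=(\tfrac d2-1)\log\tfrac1\varepsilon+\tfrac d4\log\log\tfrac1\varepsilon+O(1)\quad(d\ge3),$$
*with the following properties.*

1. $\varphi_\varepsilon(T_\varepsilon+s,\sqrt{T_\varepsilon}\,x)\Rightarrow\Phi(e^s\Psi(x))$ *on* $\mathbb R\times\mathbb R^d$.
2. *Along any sequence $\varepsilon\to0$ there is a coupling under which, almost surely, $\varphi_\varepsilon((1+s)T_\varepsilon,\sqrt{T_\varepsilon}\,x)\to\pm1$ locally uniformly on $\{s>0,\ \pm\ell(s,x)>0\}$.*

At strong coupling the limiting noise differs from the original noise, so the $L^2$ statement of [GRZ, CD] fails.

**Theorem 4 (creation of noise).** *Let $u$ solve (1) with $u_0=\lambda\rho*\xi$, for any fixed $\lambda>0$. As $\tau\to\infty$, the correlation coefficient of $u(\tau,0)$ and $P_\tau\xi(0)$ stays in a compact subset of $(0,1)$.*

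For $d\ge3$, creation of noise was proved in [PY] for small $\lambda$ and expected there for all $\lambda$.

### Method

In $d=2$ we follow the running coupling $\chi(t)=\int\mathbb E\,u(t,0)u(t,x)\,dx$. The proof has three parts.

1. A nonperturbative argument shows that the solution becomes small at some scale. Otherwise the Feynman–Kac weight would erase the influence of every $\omega_z$, and the variance would be small after all.
2. Smallness on a window of scales gives $t\chi'\approx-\frac3{4\pi}\chi^2$.
3. Separate arguments for associated and for Gaussian data show that $\chi$ cannot degenerate.

The idea of combining the maximum principle with a Poincaré inequality comes from [CD]. Running couplings for deterministic parabolic equations go back to [BKL].

## 2. Preliminaries

We treat the slightly more general equation
$$\partial_tu=\Delta u-g(t)u^3,\qquad g\text{ smooth},\quad1\le g\le8,\quad\int_0^\infty(g-1)\frac{dt}t\le12.\tag4$$
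A nonconstant $g$ is needed only for Theorem 3.

### Deterministic facts

For continuous data of polynomial growth, (4) has a unique solution of polynomial growth, and the comparison principle holds. In particular $|u(t,x)|\le(2t)^{-1/2}$.

The difference $w=u-v$ of two solutions satisfies
$$\partial_tw=\Delta w-Vw,\qquad V=g\,(u^2+uv+v^2)\ge\max\{\tfrac34u^2,\tfrac14w^2\}.$$
Let $W$ be a Brownian motion with generator $\Delta$, with expectation $\mathbf E$, and put $X_r=x+W_{t-r}$. The Feynman–Kac formula gives
$$w(t,x)=\mathbf E\big[w(s,X_s)e^{-\int_s^tV(r,X_r)dr}\big],\qquad\text{so}\qquad|w(t)|\le P_{t-s}|w(s)|.\tag5$$
Its dual form, for bounded $\zeta$, integrable $w(s)$, and $W$ started from $y$ at time $s$, is
$$\int w(t)\zeta=\int w(s,y)\,\mathbf E_{s,y}\big[\zeta(W_t)e^{-\int_s^tV(r,W_r)dr}\big]dy.\tag6$$

**Lemma 2.1.** *The following hold with constants depending only on $d$.*

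1. *If $|w(0)|\le1$ on $B(x,1)$, then $|w(t,x)|\le C$ for all $t$.*
2. *If $w(0)=0$ on $B(x,R)$, then $|w(1,x)|\le Ce^{-cR}$.*

*Proof.* The function $|w|$ is a subsolution of $\partial_tf=\Delta f-f^3/4$. The function $C/(1-|y-x|^2)$ is a supersolution on $B(x,1)$ when $C^2\ge8d+32$. This proves 1.

For 2, we now have $|w|\le C$ on $[0,1]\times B(x,R-1)$. Compare $|w|$ on this cylinder with the caloric function $2Ce^{t-(R-1)/\sqrt d}\sum_i\cosh(y_i-x_i)$. ∎

### Decorrelation at every scale

From now on $d\ge2$ and $u_0$ is admissible. Constants may depend on $d$, $\Lambda$ and the exponents $n,p,\delta$. Unless stated otherwise they do not depend on $g$ or $u_0$ in any other way. Put
$$U_t(x)=\sqrt t\,u(t,\sqrt tx),\qquad M_p(t)=\|U_t(0)\|_p,\qquad m=M_2.$$
Then $|U_t|\le1$, and $U_t$ is stationary and symmetric in law. By (5), $\|u(t,0)\|_p$ is nonincreasing. Duhamel's formula on $[t/2,t]$, where $|gu^3|\le8|u|/t$, gives
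$$\|\nabla u(t,0)\|_p\le Ct^{-1/2}\|u(t/2,0)\|_p.\tag7$$

For a function $F$ of $\omega$, write $D_zF=F-F^z$. The martingale difference decomposition and Burkholder's inequality give the standard bounds
$$|\operatorname{Cov}(F,H)|\le\sum_z\|D_zF\|_2\|D_zH\|_2,\qquad\big\|F-\mathbb E[F\mid\omega_S]\big\|_p^2\le C\sum_{z\notin S}\|D_zF\|_p^2,\tag8$$
for $p\ge2$ and $S\subset\mathbb Z^d$.

By Lemma 2.1 or by (5), admissibility implies $\|D_zu(1,x)\|_2\le Ce^{-c|x-z|}$. Since $u(1)$ is bounded, the same holds in every $L^p$ with $p<\infty$. So (5) gives, for $t\ge1$,
$$\|D_zu(t,x)\|_p\le Ck_t(x-z),\qquad k_t:=P_{t-1}e^{-c|\cdot|}\le Ct^{-d/2}e^{-c|\cdot|/(2\sqrt t)}.\tag9$$
In particular $\sum_zk_t(x-z)\le C$.

We write $\kappa$ for joint cumulants. Below, $f$ and $f_i$ denote $3$-Lipschitz maps of $[-1,1]$ to itself.

**Lemma 2.2.** *For $t\ge1$, $n\ge2$ and $0<\delta\le1$,*
$$\big|\kappa\big(f_1(U_t(x_1)),\dots,f_n(U_t(x_n))\big)\big|\le Ce^{-c\operatorname{diam}\{x_i\}}\prod_i\|f_i(U_t(0))\|_n^{1-\delta}.$$
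*Consequently, if $L_1,\dots,L_n\ge L\ge1$, then*
$$\big|\kappa\big(P_{L_1-1}f(U_t)(x_1),\dots,P_{L_n-1}f(U_t)(x_n)\big)\big|\le CL^{-(n-1)d/2}\|f(U_t(0))\|_n^{n(1-\delta)}.\tag{10}$$

*Proof.* Condition $f(U_t(x))$ on the $\omega_z$ with $|z-\sqrt tx|\le R\sqrt t$. By (8) and (9), the squared $L^2$ error is at most $Ct^{1-d/2}e^{-cR}\le Ce^{-cR}$.

Any $n$ points of diameter $D>0$ split into two groups at distance at least $D/(n-1)$. With $R=D/(2n)$, the conditioned variables in the two groups are independent, so their joint cumulant vanishes. The original cumulant is therefore $O(e^{-cD})$. By Hölder's inequality it is also $O(\prod_i\|f_i(U_t(0))\|_n)$. Interpolation gives the first claim.

For $L\le2$, (10) follows at once. For $L>2$, bound $n-1$ of the heat kernels in $L^\infty$ and the remaining one in $L^1$. ∎

The covariance $Q(t,x)=\mathbb Eu(t,0)u(t,x)$ solves
$$\partial_tQ=2\Delta Q-g\,\mathbb E\big[u(t,0)^3u(t,x)+u(t,0)u(t,x)^3\big].\tag{11}$$
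Define $\chi(t)=\int Q(t,x)\,dx\ge0$ for $t\ge1$. Lemma 2.2 lets us integrate the Duhamel form of (11) in $x$, which gives
$$t\chi'(t)=-2g(t)\,t^{d/2-1}\int\mathbb E\,U_t(0)^3U_t(x)\,dx.\tag{12}$$

We will compare $u$ with the heat flow started at an intermediate time $s\ge1$. For $\tau=Ls$, set
$$Z(t,x)=\tau^{d/4}\big(P_{\tau t-s}u(s)\big)(\sqrt\tau x).$$
Let $t,t',t_i$ lie in a fixed interval $[a,1/a]$, and let $L\ge2/a$. By Lemma 2.2,
$$\begin{aligned}\mathbb EZ(t,x)Z(t',x')&=\int p_{t+t'-2/L}\big(x-x'-y/\sqrt\tau\big)Q(s,y)\,dy\\&=\chi(s)\,p_{t+t'}(x-x')+O(s^{d/2-1}L^{-1/2}),\end{aligned}\tag{13}$$
$$|\kappa(Z(t_1,x_1),\dots,Z(t_n,x_n))|\le Cs^{n(d-2)/4}L^{-(n-2)d/4}.\tag{14}$$

## 3. The flow of the coupling in two dimensions

In this section $d=2$. Lemma 2.2 and (12) give $\chi\le Cm$ and $|t\chi'|\le C$.

### Leaving strong coupling

**Lemma 3.1.** *For every $\eta>0$ there is $T=T(\eta,\Lambda)$ such that $\min_{[1,T]}m\le\eta$.*

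*Proof.* Suppose $m>\eta$ on $[1,T]$. For a deterministic continuous path $X$, let
$$J(X)=\int_1^Tu(r,X_r)^2dr.$$
By stationarity, $\mathbb EJ(X)\ge\eta^2\log T$.

The bound $|u|\le r^{-1/2}$ and (9) give $\|D_z(u(r,x)^2)\|_2\le Cr^{-1/2}k_r(x-z)$. Hence, by (8), for $r\le r'$ and all $x,x'$,
$$|\operatorname{Cov}(u(r,x)^2,u(r',x')^2)|\le Cr^{-1/2}(r')^{-3/2}.$$
Thus $\operatorname{Var}J(X)\le C\log T$. By Chebyshev's inequality,
$$q_T:=\sup_X\mathbb Ee^{-3J(X)}\le T^{-3\eta^2/2}+\frac{C}{\eta^4\log T}.$$

Now apply (5) to $w=D_zu$ on $[1,T]$, using $V\ge\frac34u^2$. The inequalities of Minkowski and Hölder give
$$\|D_zu(T,0)\|_2\le\mathbf E\big[\|D_zu(1,X_1)\|_4\,\|e^{-\frac34J(X)}\|_4\big]\le Cq_T^{1/4}k_T(z).$$
By (8),
$$\eta^2<m(T)^2\le Cq_T^{1/2}\,T\sum_zk_T(z)^2\le Cq_T^{1/2}.$$
This is false for large $T$. ∎

### A closed equation for the coupling

Put $b=3/(4\pi)$. The notation $O(\eta^{a-})$ means $O(\eta^{a-\delta})$ for every $\delta>0$.

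**Lemma 3.2.** *Let $0<\eta\le1$ and $t\eta^{30}\ge1$. If $m\le\eta$ on $[t\eta^{30},t]$, then for all $p<\infty$,*
$$M_p(t)=O(\eta^{1-}),\qquad m(t)^2=\frac{\chi(t)}{8\pi}+O(\eta^{4-}),\qquad t\chi'(t)=-b\,g(t)\chi(t)^2+O(\eta^{6-}).$$

*Proof.* We may assume that $\eta\le1/2$ and that $p$ is even.

*Step 1: three estimates.* Let
$$Y=\sqrt L\,\big(P_{L-1}f(U_s)(x)-\mathbb Ef(U_s(0))\big).$$
The moment-cumulant formula gives $\|Y\|_p\le C\max_{2\le n\le p}|\kappa_n(Y)|^{1/n}$. By (10), we therefore have both
$$\|Y\|_p\le C\|f(U_s(0))\|_p^{1-\delta}\qquad\text{and}\qquad\|Y\|_p\le C\big(\|f(U_s(0))\|_2^{1-\delta}+L^{-1/6}\big).$$
Let $r=Ls$ with $L,s\ge1$. The second bound with $f(x)=|x|$, together with $|u(r)|\le P_{r-s}|u(s)|$, gives
$$M_p(r)\le C\big(\sqrt L\,m(s)+m(s)^{1-\delta}+L^{-1/6}\big).\tag{15}$$
The second bound with $f(x)=x$ gives
$$\sqrt r\,\|P_{r-s}u(s)(0)\|_p\le C\big(m(s)^{1-\delta}+L^{-1/6}\big).\tag{16}$$
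The field $u^3$ is centred by symmetry. So Duhamel's formula and the first bound with $f(x)=x^3$ give
$$\sqrt r\,\|u(r,0)-P_{r-s}u(s)(0)\|_p\le C\int_s^rM_{3p}(r')^{3(1-\delta)}\frac{dr'}{r'}.\tag{17}$$

*Step 2: all moments are small.* Taking $L=\eta^{-3/2}$ in (15) gives $M_p=O(\eta^{1/4})$ on $[t\eta^{24},t]$, for every $p$. Insert this into (16) and (17) with $L=\eta^{-8}$. We obtain $M_p=O(\eta^{3/4-})$ on $[t\eta^{16},t]$. One more application gives $M_p=O(\eta^{1-})$ on $[t\eta^8,t]$.

*Step 3: Gaussian closure.* Take $\tau=t$ and $s=t\eta^8$ in the definition of $Z$. By (17),
$$\|U_t(x)-Z(1,x)\|_p=O(\eta^{3-}).$$
By (12) and Lemma 2.2, $r\chi'(r)=O(\eta^{4-})$ on $[s,t]$, so $\chi(s)=\chi(t)+O(\eta^{4-})$. Since $p_2(0)=1/(8\pi)$, (13) gives the formula for $m(t)^2$.

Next write
$$\mathbb EU_t(0)^3U_t(x)=3m(t)^2\,\mathbb EU_t(0)U_t(x)+\kappa\big(U_t(0),U_t(0),U_t(0),U_t(x)\big).$$
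Replacing $U_t$ by $Z(1,\cdot)$ changes the cumulant by $O(\eta^{6-})$, and the cumulant of $Z$ is $O(\eta^8)$ by (14). The cumulant of $U_t$ is also $O(e^{-c|x|})$ by Lemma 2.2. Its integral in $x$ is therefore $O(\eta^{6-})$.

So (12) gives $t\chi'=-6gm^2\chi+O(\eta^{6-})$. Substituting the formula for $m^2$ finishes the proof. ∎

### Integrating the flow

Let $\gamma=1/300$ and define the envelope
$$N(t)=\max\Big\{t^{-\gamma},\ \sup_{1\le s\le t}(s/t)^\gamma m(s)\Big\}\le1.$$
Since $27\gamma<1/10$, Lemma 3.2 applies at every $t\ge1$ with $\eta=N(t)^{9/10}$. Thus
$$M_p\le CN^{1/2},\qquad\Big|m^2-\frac\chi{8\pi}\Big|\le CN^3,\qquad|t\chi'+bg\chi^2|\le CN^5.\tag{18}$$

**Proposition 3.3.** *There is $t_0\in[1,\infty]$, depending on $g$ and the law of $u_0$, such that $N(t)\le Ct^{-\gamma}$ for $1\le t<t_0$. If $t_0\le T<\infty$, then for $t\ge2$,*
$$\chi(t)=\frac{1+O((\log t)^{\delta-1})}{b\log t},\qquad m(t)^2=\frac{1+O((\log t)^{\delta-1})}{6\log t},\qquad M_p(t)=O((\log t)^{\delta-1/2}).\tag{19}$$
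*The constants in (19) depend only on $\Lambda,T,p,\delta$.*

*Proof.* Fix a small $\eta_0=\eta_0(\Lambda)$. Since $m(r)\le\sqrt{r/s}\,m(s)$ for $r\ge s$, we have
$$N(Ls)\le\max\{L^{-\gamma},\sqrt L\,m(s)\}.$$
Take $L=\eta_0^{-1/\gamma}$ and apply Lemma 3.1. We find $t_*\le C$ with $N(t_*)\le\eta_0$.

Let $t_0$ be the first time $t\ge t_*$ at which $N(t)=m(t)$, with $t_0=\infty$ if there is none. The function $t^\gamma N(t)$ is constant on $[t_*,t_0)$. This proves the first claim.

Suppose $t_0<\infty$. Then $m(t_0)=N(t_0)\le\eta_0$, so (18) gives
$$N(t_0)^2<\chi(t_0)\le9\pi\eta_0^2.$$
We claim that $N^2<\chi$ on $[t_0,\infty)$. If not, let $t_1$ be the first time of equality. On $[t_0,t_1]$ we have
$$t\chi'=-bg\chi^2+O(\chi^{5/2}),\qquad m^2=\frac{\chi}{8\pi}+O(\chi^{3/2}).$$
For small $\eta_0$ it follows that $\chi$ decreases there, and that
$$\tfrac b2\chi^2\le-t\chi'\le9b\chi^2\le2\gamma\chi,\qquad m^2\le\chi/2.\tag{20}$$
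In particular $t^{2\gamma}\chi(t)$ is nondecreasing on $[t_0,t_1]$. Hence
$$t_1^{2\gamma}N(t_1)^2=\sup_{t_0\le s\le t_1}s^{2\gamma}m(s)^2\le\tfrac12t_1^{2\gamma}\chi(t_1),$$
a contradiction.

So (20) holds for all $t\ge t_0$. Since $\chi(t_0)\ge T^{-2\gamma}$, it gives $\chi(t)\asymp1/\log t$ and $m(t)^2\le C/\log t$ for large $t$. Lemma 3.2 now applies with $\eta=C(\log t)^{-1/2}$, and yields
$$t\,(1/\chi)'=bg+O((\log t)^{\delta-1}).$$
Integrating and using (4) gives the formula for $\chi$. The other two statements in (19) follow from Lemma 3.2. ∎

If $t_0=\infty$, alternative (B) holds. We next exclude this for the two classes in Theorem 1.

## 4. Nondegeneracy

### Associated data

Let $d\ge2$ and let $u_0$ be associated. Approximate $u_0$ by monotone interpolations of finitely many of its values. The comparison principle and (5) then show that $u(t)$ is associated.

On the range of $u(t)$, the function $\frac3{2t}x-x^3$ is nondecreasing. So (11) gives
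$$Q\ge0,\qquad\partial_tQ\ge2\Delta Q-24Q/t.\tag{21}$$
If $u_0$ is not almost surely zero, then $Q(s,0)>0$ for small $s$, and (21) implies $m(1)>0$.

**Lemma 4.1.** *Let $u_0$ be associated, with $m(1)\ge\mu>0$. Suppose that $\beta>0$ and that $M_p(t)\le C_pt^{-2\beta}$ on $[1,T]$ for all $p$. Then $\chi(T)\ge c$, where $c>0$ depends only on $d,\Lambda,\mu,\beta$ and $(C_p)$.*

*Proof.* The function $Q(1,\cdot)$ is nonnegative, is Lipschitz by (7), and has $Q(1,0)\ge\mu^2$. Hence $\chi(1)\ge c$. By (21), $\chi(t)\ge ct^{-24}$.

For $0<\theta\le1$, let $f(x)=\max\{-\theta,\min\{x,\theta\}\}^3$. The function $3\theta^2x-f(x)$ is nondecreasing, so
$$\mathbb Ef(U_t(0))U_t(x)\le3\theta^2\,\mathbb EU_t(0)U_t(x).$$
Also $|x^3-f(x)|\le\mathbf 1_{|x|>\theta}$ on $[-1,1]$. By (12) and Lemma 2.2 with $\delta=1/2$,
$$-t\chi'\le48\theta^2\chi+Ct^{d/2-1}\,\mathbb P(|U_t(0)|>\theta)^{1/4}.$$
Take $\theta=t^{-\beta}$. By Markov's inequality with large $p$, the last term is at most $Ct^{-25}\le C\chi/t$. So $-t\chi'\le C(t^{-2\beta}+t^{-1})\chi$, and integration proves the lemma. ∎

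**Corollary 4.2.** *If $d=2$, $u_0$ is associated and $m(1)\ge\mu>0$, then $t_0\le T(\Lambda,\mu)<\infty$.*

*Proof.* For $t<t_0$, (18) gives $M_p(t)\le Ct^{-\gamma/2}$. By Lemma 4.1, $c\le\chi(t)\le Cm(t)\le Ct^{-\gamma}$. This bounds $t$. ∎

### Gaussian data with an arbitrary kernel

Let $g=1$ and $u_0=\rho*\xi$, with $\rho$ as in Theorem 1. This datum is admissible, with $\omega_z$ the restriction of $\xi$ to $z+[0,1)^d$. The following notation is used again in Section 7, for all $d\ge2$.

Fix $\psi\in C_c^\infty$ with $\int\psi=1$, and put $\phi=\rho*\psi$. The Fourier transforms of $\rho$ and $\psi$ are nonzero real analytic functions, so $\hat\phi\ne0$ almost everywhere.

Let $u^\alpha$ be the solution with $\xi$ replaced by $\xi+\alpha\psi$. Its datum is $u_0+\alpha\phi$. By (5) and dominated convergence, $\partial_\alpha u^\alpha$ exists and solves the linear equation with potential $3(u^\alpha)^2$ and datum $\phi$. Define
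$$h_t(y)=\mathbf E_{0,y}\exp\Big(-3\int_0^tu(r,W_r)^2dr\Big).$$
By (6) and Jensen's inequality,
$$\int\partial_\alpha u^\alpha(t,x)\big|_{\alpha=0}\,dx=\int h_t\phi,\qquad\mathbb Eh_t(0)\ge\exp\Big(-3\int_0^t\mathbb Eu(r,0)^2dr\Big).\tag{22}$$

Let $S_x$ denote translation of the noise, and set
$$\langle F,H\rangle_*=\int\operatorname{Cov}(F\circ S_x,H)\,dx.$$
We use this form on the span of the variables $u(t,0)$, $t\ge1$, and the square integrable functions of $\xi$ that depend on a bounded region. The integrals converge absolutely by (8) and (9). The form is positive semidefinite, because $\langle F,F\rangle_*$ is the limit of $|K|^{-1}\operatorname{Var}\int_KF\circ S_x\,dx$ over large cubes $K$. Note that $\langle u(t,0),u(t,0)\rangle_*=\chi(t)$.

**Proposition 4.3.** *For these data in $d=2$, we have $t_0<\infty$.*

*Proof.* Suppose $t_0=\infty$. Then $\chi(t)\to0$ and $\int_0^\infty\mathbb Eu(r,0)^2dr<\infty$. The functions $h_t$ decrease to a limit $h$, and $\bar h:=\mathbb Eh(0)>0$ by (22).

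*Step 1: $\int h\phi=0$ almost surely.* Let $H$ be a polynomial in finitely many variables $\xi(\psi_i)$, with $\psi_i\in C_c^\infty$. Put $H'=H\xi(\psi)-\partial_\psi H$, where $\partial_\psi$ is the derivative in the direction $\psi$. Gaussian integration by parts, (22) and Cauchy–Schwarz give
$$\Big|\mathbb E\Big[H\int h_t\phi\Big]\Big|=|\langle u(t,0),H'\rangle_*|\le C_H\sqrt{\chi(t)}\to0.$$
Such $H$ are dense in $L^2$, which proves the claim.

*Step 2: $h$ is constant.* Let $f_n$, $n\ge1$, be the Wiener chaos kernels of $h(0)$. Since $h(y)=h(0)\circ S_y$, the $n$th kernel of $\int h\phi$ has Fourier transform
$$\hat\phi(k_1+\dots+k_n)\,\hat f_n(k_1,\dots,k_n).$$
This vanishes by Step 1, so $f_n=0$. Hence $h(y)=\bar h$ almost surely, for each $y$.

*Step 3: contradiction.* By the Cameron–Martin theorem, Step 2 remains true with $\xi+\alpha\psi$ in place of $\xi$. So for every $\alpha$, $t$ and $y$, almost surely,
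$$\mathbf E_{0,y}\exp\Big(-3\int_0^tu^\alpha(r,W_r)^2dr\Big)\ge\bar h.$$
Apply (6) to $\partial_\alpha u^\alpha$ with $\zeta=\phi$, and write $\phi(W_t)=\phi(y)+(\phi(W_t)-\phi(y))$. This gives
$$\frac d{d\alpha}\,\mathbb E\int u^\alpha(t)\phi\ \ge\ \bar h\int\phi^2-C\sqrt t\,\sup|\nabla\phi|\int|\phi|.$$
For a small fixed $t$, the right side is a positive constant independent of $\alpha$. This is impossible, since $|u^\alpha(t)|\le(2t)^{-1/2}$ for all $\alpha$. ∎

## 5. The Gaussian limit

**Proposition 5.1.** *Consider a family of pairs $(g,u_0)$ with a common $\Lambda$. If $d=2$, assume that $t_0$ is bounded over the family. If $d\ge3$, assume that the data are associated and that $m(1)$ is bounded below. Put*
$$v_\tau(t,x)=\chi(\tau)^{-1/2}\tau^{d/4}u(\tau t,\sqrt\tau x).$$
*Then $\|v_\tau(1,0)\|_p$ is bounded for large $\tau$, uniformly over the family. Moreover $v_\tau\Rightarrow P_t\xi$ as $\tau\to\infty$, even if the member of the family depends on $\tau$. If $d\ge3$, then also*
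$$\chi\asymp1,\qquad|\chi(\tau)-\chi(s)|\le Cs^{1-d/2}\quad(1\le s\le\tau).\tag{23}$$

*Proof.* We first choose $s=s(\tau)\to\infty$ so that $\chi(s)/\chi(\tau)\to1$ and
$$\|v_\tau(t,x)-\chi(\tau)^{-1/2}Z(t,x)\|_2\to0,\tag{24}$$
uniformly for $t$ in compact subsets of $(0,\infty)$.

For $d=2$, take $s=\tau/(\log\tau)^4$. Both claims follow from (17) and (19). In fact the difference in (24) is $O((\log\tau)^{\delta-1})$ in every $L^p$.

For $d\ge3$, (8) and (9) give $\|u(t,0)\|_p\le Ct^{-d/4}$ and $\chi\le C$. Lemma 4.1 then gives $\chi\ge c$. The remaining estimates in this case follow [PY]. By Hölder's inequality,
$$\|D_z(u(r,x)^3)\|_2\le Cr^{-d/2}k_r(x-z).$$
Since $P_{t-r}k_r=k_t$, (8) yields
$$\|P_{t-r}(u(r)^3)(x)\|_2\le Cr^{-d/2}t^{-d/4},\qquad|\chi'(r)|\le Cr^{-d/2}.$$
This proves (23). With Duhamel's formula it proves (24) for $s=\log\tau$.

With either choice of $s$, (13) shows that the covariance of $\chi(\tau)^{-1/2}Z$ tends to $p_{t+t'}(x-x')$. By (14), its cumulants of order $n\ge3$ tend to zero; for $d=2$ they are $O((\log\tau)^{4-3n/2})$. So the finite-dimensional laws of $v_\tau$ converge to those of $P_t\xi$. The estimates above also bound every moment of $v_\tau(t,x)$, locally uniformly in $t$.

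Finally,
$$\partial_tv_\tau=\Delta v_\tau-g(\tau t)\chi(\tau)\tau^{1-d/2}v_\tau^3,$$
and the coefficient is bounded. Interior parabolic $L^p$ estimates bound the moments of local Hölder norms of $v_\tau$. This gives tightness. ∎

**Proof of Theorem 1.** If $t_0=\infty$, Proposition 3.3 gives (B). Otherwise (19) and Proposition 5.1 give (A). The last assertions follow from Corollary 4.2 and Proposition 4.3. ∎

**Proof of Theorem 2.** Consider all data $u_0=\lambda\rho*\xi$ with $\lambda\ge\lambda_0>0$, and all $g$ as in (4). These data are associated. They have a common $\Lambda$, because $\rho$ has compact support.

For each $R$, the event $\{\lambda_0\rho*\xi\ge1\text{ on }B(0,R)\}$ has positive probability, by the Cameron–Martin theorem. On this event, $\min\{u_0,1\}$ agrees with the constant datum $1$ on $B(0,R)$. Comparison and Lemma 2.1 then give
$$u(1,0)\ge17^{-1/2}-Ce^{-cR}\ge1/5$$
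for a fixed large $R$. So $m(1)$ is bounded below, uniformly in $\lambda$ and $g$.

By Corollary 4.2, Proposition 5.1 applies to this family in every dimension $d\ge2$. Now take $g=1$ and $\tau=\varepsilon^{-2}$. Then
$$u_\varepsilon(t,x)=\varepsilon^{-1}u(t/\varepsilon^2,x/\varepsilon)=\varepsilon^{d/2-1}\chi(\varepsilon^{-2})^{1/2}\,v_\tau(t,x).$$
The theorem follows from (19) and (23). ∎

## 6. Proof of Theorem 3

As in [HLR], we compose a growing, nearly Gaussian field with $\Phi$, and then use deterministic front propagation.

### Formation of fronts

Fix a smooth function $\bar g$ with values in $[1,8]$, equal to $e^{2t}$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $v$ solve $\partial_tv=\Delta v-\bar gv^3$ with datum (3). Writing $\varphi=\varphi_\varepsilon$, we have $\varphi=e^tv$ for $t\le1$.

Also $v(t,x)=\varepsilon^{-1}u(t/\varepsilon^2,x/\varepsilon)$, where $u$ solves (4) with $g(t)=\bar g(\varepsilon^2t)$. This $u$ belongs to the family in the proof of Theorem 2. Put $\sigma=\varepsilon^{d/2-1}\chi(\varepsilon^{-2})^{1/2}$. Proposition 5.1 and (7) give, for small $\varepsilon$ and $t\ge1$,
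$$\|v(t,0)\|_p+\sqrt t\,\|\nabla v(t,0)\|_p\le C\sigma t^{-d/4}.\tag{25}$$

Choose $T=T_\varepsilon\to\infty$ such that $\sigma e^T(8\pi T)^{-d/4}\to1$. By (19) and (23), we can take $T_\varepsilon$ of the form stated in the theorem, and $\chi(T\varepsilon^{-2})/\chi(\varepsilon^{-2})\to1$.

Let $y=e^tv$. The field $(8\pi)^{d/4}P_1\xi$ has the law of $\Psi$. So Proposition 5.1 with $\tau=T\varepsilon^{-2}$ gives
$$y(T+s,\sqrt Tx)\Rightarrow e^s\Psi(x).\tag{26}$$

Set $w=\varphi-\Phi(y)$. Since $y\Phi'(y)=\Phi-\Phi^3$,
$$\partial_tw=\Delta w+(1-V)w+\mathcal R,\qquad\mathcal R=\bar g\,e^t\,\Phi'(y)v^3+\Phi''(y)|\nabla y|^2,$$
where $V=\varphi^2+\varphi\Phi(y)+\Phi(y)^2\ge0$. We have $|\Phi'|\le1$, $|\Phi''(y)|\le3|y|$ and $|y-\Phi(y)|\le|y|^3$. So (25) gives
$$\|w(1,0)\|_p\le C\sigma^3,\qquad\|\mathcal R(t,0)\|_p\le C\sigma^3e^{3t}t^{-3d/4-1}\quad(t\ge1).$$
By the maximum principle,
$$|w(t)|\le e^{t-1}P_{t-1}|w(1)|+\int_1^te^{t-r}P_{t-r}|\mathcal R(r)|\,dr.$$
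Hence $\|w(t,0)\|_p\le C\sigma^3e^{3t}t^{-3d/4-1}$. For bounded $|t-T|$, both $w$ and $\mathcal R$ are therefore $O(1/T)$ in every $L^p$.

The potential $V$ is bounded for $t\ge1$, because $|\varphi|\le(1-e^{-2t})^{-1/2}$. By interior parabolic estimates, the supremum of $|w|$ over a unit cylinder at such times is $O(1/T)$ in every $L^p$. By (25) and Sobolev embedding, the supremum of $|y(T,\cdot)|$ over a unit ball is bounded in every $L^p$.

Fix $S$. A union bound with large $p$ shows that, with probability tending to one,
$$|w(t,x)|\le T^{-1/2}\quad\text{and}\quad|y(T,x)|\le T^{1/8}\qquad\text{for }|t-T|\le S,\ |x|\le T^2.\tag{27}$$
Together with (26), this proves part 1.

### Motion of fronts

We use the following theorem of Barles and Souganidis [BS, Theorem 4.1]; see also [ESS].

> Let $f:\mathbb R^d\to[-1,1]$ be Lipschitz and constant outside a compact set. Let $\ell^f$ be the level set flow started from a bounded Lipschitz function with the same sign as $f$. As $T\to\infty$, the solution of $\partial_s\phi=\Delta\phi+T(\phi-\phi^3)$ with datum $f$ tends to $\pm1$ locally uniformly on $\{s>0,\ \pm\ell^f>0\}$.

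Since $|\Phi(y)|\le1-\frac1{2(1+y^2)}$, (27) implies that $|\varphi(T,x)|\le1$ for $|x|\le T^2$, with probability tending to one. Apply Skorokhod's representation theorem jointly to $\varphi(T,\sqrt T\,\cdot)$ and the indicator of this event. We may then assume that, almost surely, the event holds eventually and $\varphi(T,\sqrt T\,\cdot)\to\Phi(\Psi)$ locally uniformly.

Truncating $\varphi(T)$ to $[-1,1]$ changes the solution at time $t\ge T$ by at most $e^{t-T}P_{t-T}\mathbf 1_{|x|>T^2}$. This tends to zero uniformly for $t\le CT$ and $|x|\le C\sqrt T$. So we may assume $|\varphi|\le1$ for $t\ge T$.

Define
$$\ell_0^n=\max\big\{-1,\ \min\{\ell_0,\,n-|x|\}-1/n\big\},\qquad K_n=\{\ell_0^n\ge-1/(2n)\}.$$
The set $K_n$ is a compact subset of $\{\Psi>0\}$. Choose $\eta_n\in(0,1)$ such that $\Phi(\Psi)\ge2\eta_n$ on $K_n$, and put
$$f_n=\max\{-1,\min\{\eta_n,2n\ell_0^n\}\}.$$
Then $f_n$ has the same sign as $\ell_0^n$ and equals $-1$ outside $K_n$. For small $\varepsilon$ we have $f_n\le\varphi(T,\sqrt T\,\cdot)$ everywhere.

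Let $\ell^n$ be the level set flow started from $\ell_0^n$. By comparison and the quoted theorem, $\varphi((1+s)T,\sqrt Tx)\to1$ locally uniformly on $\{s>0,\ \ell^n>0\}$.

The functions $\ell_0^n$ are uniformly bounded and $1$-Lipschitz, and they converge locally uniformly to $\ell_0$. By stability and uniqueness of viscosity solutions [Gi], $\ell^n\to\ell$ locally uniformly. So every compact subset of $\{\ell>0\}$ lies in some $\{\ell^n>0\}$. The same argument for $-\varphi$ completes the proof. ∎

## 7. Proof of Theorem 4

Absorb $\lambda$ into $\rho$, and use the notation of Section 4. Constants may now depend on $\rho$.

**Reduction.** Let $K_s$ be the expectation, at time $s$, of the solution of the linear equation with potential $3u^2$ and datum $\rho$. Gaussian integration by parts and stationarity give
$$\mathbb E[u(s,x)\xi(\zeta)]=(K_s*\zeta)(x)$$
for Schwartz functions $\zeta$. Moreover $0\le K_s\le P_s\rho$, and
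$$a(s):=\int K_s=\mathbb Eh_s(0)\int\rho=\langle u(s,0),\xi(\psi)\rangle_*.$$
Take $s=s(\tau)$ and $L=\tau/s$ as in Proposition 5.1. Then
$$\mathbb E\big[Z(1,0)\,\tau^{d/4}P_\tau\xi(0)\big]=\tau^{d/2}(p_{2\tau-s}*K_s)(0)=a(s)p_2(0)+O(L^{-1/2}).$$
By (13) and (24), the correlation coefficient in the theorem is $a(s)/\sqrt{\chi(s)}+o(1)$.

**Lower bound.** We use Jensen's inequality (22), as in [PY]. For $d=2$, (19) gives
$$3\int_0^s\mathbb Eu(r,0)^2dr=\tfrac12\log\log s+O(1).$$
For $d\ge3$ this integral is bounded. In both cases $a(s)\ge c\sqrt{\chi(s)}$.

**Upper bound.** We claim that, uniformly in $\alpha\in\mathbb R$ and $s\ge1$,
$$\Big|\mathbb E\int\big(u^\alpha(s)-u(s)\big)\Big|\le C_0\,a(s).\tag{28}$$

Suppose the data of two solutions $u,v$ agree outside a fixed ball. Lemma 2.1 and (5) give
$$|u-v|(1,y)\le Ce^{-c|y|},\qquad|u-v|(t)\le Ct^{-d/2}\quad(t\ge1).$$
So the potentials $3u^2$, $3v^2$ and $u^2+uv+v^2$ differ by $O(t^{-3/2})$. Their Feynman–Kac weights on $[1,s]$ are therefore comparable, with deterministic constants. Put
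$$h_{1,s}(y)=\mathbf E_{1,y}\exp\Big(-3\int_1^su(r,W_r)^2dr\Big).$$
By (6), the left side of (28) is at most $C\,\mathbb Eh_{1,s}(0)$.

The event $\mathcal E=\{|u_0|\le1\text{ on }B(0,2)\}$ has positive probability and depends on $\xi$ in a bounded set. Resampling $\xi$ in that set changes $h_{1,s}$ by a bounded factor. Hence, for all $y$,
$$\mathbb E[\mathbf 1_{\mathcal E}h_{1,s}(y)]\ge c\,\mathbb Eh_{1,s}(0).$$
On $\mathcal E$, Lemma 2.1 gives $|u|\le C$ on $[0,1]\times B(0,1)$. Restrict to Brownian paths that stay in $B(0,1)$ until time $1$, and use the Markov property. This gives $\mathbb Eh_s(0)\ge c\,\mathbb Eh_{1,s}(0)$, which proves (28).

Now fix $\alpha=C_0+1$, and let $H=\exp(\alpha\xi(\psi)-\frac12\alpha^2\int\psi^2)$. By the Cameron–Martin formula,
$$\langle u(s,0),H\rangle_*=\mathbb E\int(u^\alpha(s)-u(s)),\qquad\langle\xi(\psi),H\rangle_*=\alpha.$$
The variable $F=u(s,0)-a(s)\xi(\psi)$ satisfies $\langle F,F\rangle_*=\chi(s)-a(s)^2$. By (28) and Cauchy–Schwarz,
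$$a(s)\le|\langle F,H\rangle_*|\le C\sqrt{\chi(s)-a(s)^2}.$$
Thus $a(s)^2/\chi(s)\le C^2/(1+C^2)<1$. ∎
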